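\documentclass[reqno]{amsart}
\usepackage[a4paper,centering,vscale=0.75,hscale=0.75]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\cF{\mathscr{F}}
\def\cG{\mathscr{G}}
\def\OO{\mathcal{O}}
\def\mm{\mathfrak{m}}
\def\eps{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Krylov--Safonov estimates for backward SPDEs]
{Krylov and Krylov--Safonov estimates\\ for conditional laws and backward stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B65, 35R60, 60G35, 60H15}
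\keywords{Backward stochastic PDE; measurable coefficients; common noise;
Krylov estimate; H\"older continuity; duality method; nonlinear filtering.}

\begin{abstract}
Backward stochastic parabolic equations in non-divergence form are considered,
with all coefficients merely measurable in time, space and chance.
The Aleksandrov maximum principle and the Krylov--Safonov H\"older estimate
are proved, with deterministic constants. Both follow by duality from
two estimates on the law of an It\^o process conditioned on part of its noise.
The first extends Krylov's $L^{d+1}$ inequality to test functions depending
on the whole path of the conditioning noise. The second bounds the conditional
density from below. As applications, the filter of a partially observed diffusion
with correlated noise and measurable coefficients is shown to have a positive
density at almost every time, and interior $C^{1,\alpha}$ estimates are derived
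for translation invariant stochastic Isaacs equations.
\end{abstract}

\maketitle

\section{Introduction}

We study the backward stochastic parabolic equation
\begin{equation}\label{bspde}
-\d u=\Big(\tfrac12a^{ij}\partial_{ij}u+\sigma^{ik}\partial_iv^k
+b^i\partial_iu+f\Big)\d t-v^k\,\d W^k
\qquad\text{in }(0,T)\times\OO=:Q\,,
\end{equation}
together with the It\^o processes
\begin{equation}\label{ito}
\d X_t=b_t\,\d t+\sigma_t\,\d W_t+\bar\sigma_t\,\d\bar W_t\,.
\end{equation}
Here $\OO\subset\R^d$ is a bounded open set, $W$ and $\bar W$ are independent
Wiener processes, and repeated indices are summed. We call $W$ the common noise
and $\bar W$ the private noise. The coefficients of \eqref{bspde} and the unknown
pair $(u,v)$ are adapted to $W$. If the coefficients of \eqref{ito} are those of
\eqref{bspde} evaluated at $X_t$, with $a=\sigma\sigma^*+\bar\sigma\bar\sigma^*$,
then \eqref{bspde} is the adjoint of the stochastic Fokker--Planck equation
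solved by the conditional law of $X_t$ given $W$.

Without common noise, the theory of equations with measurable coefficients
rests on two results. Krylov's estimate \cite[Ch.~2]{kry-book} bounds
$\E\int f(t,X_t)\,\d t$ by the $L^{d+1}$ norm of $f$; its analytic form is the
parabolic Aleksandrov maximum principle \cite{kry76,tso}. The theorem of
Krylov \& Safonov \cite{ks79,ks80} says that $X$ hits any set of positive
measure with a probability bounded from below; its analytic form is the H\"older
continuity of solutions. Since linearising a fully nonlinear equation produces
coefficients with no known continuity, the regularity theory of such equations
starts from these two results.

It is natural to ask whether they survive in the presence of a common noise.
Conditional laws are the basic object of nonlinear filtering, where $W$ is the
observation, and of mean--field models \cite{hss,lsz}. Equation \eqref{bspde}
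is the linearisation of the stochastic Hamilton--Jacobi--Bellman equations
of Peng \cite{peng} and of their counterparts for games \cite{qiu-zhang}.
When the intensity of the common noise is controlled, the coefficient $\sigma$
of the linearised equation is only measurable.

This is where the difficulty lies. If $\sigma=0$, one can freeze the path of $W$
and apply the classical theorems. If $\sigma$ is smooth in space, one can remove
it by a stochastic flow or freeze $W$ as a rough path (see \cite{bank} for the
latter approach to control problems), at the price of constants involving
derivatives of $\sigma$. For measurable $\sigma$ neither device is available,
and it is not even clear that the conditional law has a density.

The literature on \eqref{bspde} is by now extensive. Sobolev estimates
are obtained in \cite{du-meng,du-qiu-tang} for leading coefficients that are
uniformly continuous in space. Schauder estimates are due to Tang \& Wei
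\cite{tang-wei} for deterministic coefficients, and very recently to Li, Tang \& Ye
\cite{li-tang-ye} for random ones. For measurable coefficients, Qiu \& Tang
\cite{qiu-tang} prove boundedness of solutions to equations in divergence form.
Viscosity solutions of fully nonlinear equations are treated in \cite{qiu26}.
On the forward side, the standard existence results for the conditional density
\cite{kry-roz,pardoux,kurtz-xiong,kry-filt} assume at least Lipschitz
diffusion coefficients. To the best of our knowledge, neither Krylov's estimate
nor the Krylov--Safonov theorem has been established for measurable $\sigma$.

We prove both. The strategy comes from the work of Scarpa \cite[\S\,6.2]{scarpa}
on optimal control of a stochastic Cahn--Hilliard equation. There, a backward
equation has a coefficient too irregular for direct estimates, and its solution
is bounded by pairing it with a forward problem that can be estimated.
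We use the same principle, the underlying duality being the one of \cite{pardoux}.
All the analysis is done on \eqref{ito}, and equation \eqref{bspde} is used only once,
to obtain the duality relation. Two forward estimates are needed.

The first is an upper bound on the conditional density $\rho$. We follow in time
the maximal covariance between the conditional law and the uniform law on the
unit ball. The common noise cannot decrease this quantity on average, however
rough $\sigma$ is. The private noise increases it at a rate controlling
$\int\rho^{1+1/d}$, by the Monge--Amp\`ere equation. The use of a transport map
with the arithmetic--geometric mean inequality is familiar from the isoperimetric
inequality and from Serre's compensated integrability \cite{serre}, and the
monotonicity of maximal covariances along martingales is known from the study of
the convex order \cite{wiesel-zhang}.

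The second is a lower bound on $\rho$. The classical covering argument enlarges
the target set backward in time, and this destroys adaptedness when the set is
random. We work instead with the density itself, in the spirit of Fabes \& Stroock
\cite{fabes-stroock}. We cover the set where $\rho$ is small by cylinders
pointing forward in time, selected in chronological order. A change of drift
in the private noise shows that, on average, $\rho$ takes intermediate values on a fixed
fraction of each cylinder. As in De Giorgi's method, there is no room for
this to happen at many different levels.

The paper is organised as follows. The assumptions and the main results are in
Section~\ref{sec:main}. The upper and lower bounds are proved in
Sections~\ref{sec:upper} and \ref{sec:lower}. Section~\ref{sec:back} transfers
them to the backward equation, and Section~\ref{sec:app} contains the applications.

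\section{Setting and assumptions}\label{sec:main}

On a stochastic basis $(\Omega,\cF,(\cF_t)_{t\ge0},\P)$ with the usual conditions,
let $(W,\bar W)$ be a standard $(\cF_t)$--Wiener process in $\R^m\times\R^d$.
We fix a $\sigma$-algebra $\cG_0\subset\cF_0$, let $\cG_t$ be generated by $\cG_0$,
$(W_s)_{s\le t}$ and the null sets, and put $\cG:=\cG_\infty$.
The increments of $W$ after time $t$ are independent of $\cF_t\vee\sigma(\bar W)$.
Hence $(\cG_t)$--martingales are $(\cF_t)$--martingales, and
\begin{equation}\label{immersion}
\operatorname{Law}(\xi\,|\,\cG)=\operatorname{Law}(\xi\,|\,\cG_t)
\qquad\text{if $\xi$ is $\cF_t\vee\sigma(\bar W)$--measurable.}
\end{equation}
By the representation theorem, $(\cG_t)$--martingales have continuous versions.

A \emph{random field} is a $\cG\otimes\mathscr B(\R_+\times\R^d)$--measurable function,
and random sets are defined accordingly. A field is \emph{adapted} if it is
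progressively measurable for $(\cG_t)$. We write $\mm:=\P\otimes\d t\otimes\d x$,
$B_r(x)$ for open balls, and $|\cdot|$ for Lebesgue measure. The letter $c$ stands
for positive constants that may vary between occurrences. Unless otherwise stated,
they depend only on $d$ and on two fixed numbers $0<\lambda\le1\le\Lambda$.
No constant in the results depends on $m$.

For the process \eqref{ito} we set $\bar a:=\bar\sigma\bar\sigma^*$ and consider
the following assumptions.
\begin{description}
\item[A1] $X_0$ is $\cF_0$--measurable; $b$, $\sigma$, $\bar\sigma$ are
$(\cF_t)$--progressively measurable with values in $\R^d$, $\R^{d\times m}$,
$\R^{d\times d}$; and $\E\int_0^T(|b_t|+|\sigma_t|^2+|\bar\sigma_t|^2)\,\d t<\infty$ for all $T$.
\item[A2] $|b|\le\Lambda$, $\ \bar a\ge\lambda I$, and $\sigma\sigma^*+\bar a\le\Lambda I$.
\end{description}
We call $X$ \emph{admissible} if both hold. No Markov structure is required.

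Our first result is the conditional form of Krylov's estimate. It needs
neither bounds nor ellipticity.

\begin{thm}\label{thm1}
Assume {\bf A1}. For every $T>0$ and every random field $f\ge0$,
\begin{equation}\label{krylov}
\E\int_0^T(\det\bar a_t)^{\frac1{d+1}}f(t,X_t)\,\d t
\le c_d\Big(\E|X_T-X_0|+\E\int_0^T|b_t|\,\d t\Big)^{\frac d{d+1}}
\Big(\E\int_0^T\!\!\int_{\R^d}f^{d+1}\Big)^{\frac1{d+1}},
\end{equation}
where $c_d:=\big(2d^{-1}|B_1|^{-1/d}\big)^{d/(d+1)}$.
\end{thm}

Let $\mu_t$ be the time marginals of a regular conditional law of $X$ given $\cG$.
By \eqref{immersion}, $\mu_t$ is also the law of $X_t$ given $\cG_t$.
If $X$ is admissible, \eqref{krylov} shows that $\P(\d\omega)\,\d t\,\mu_t(\d x)$
has a density $\rho$ with respect to $\mm$, and that
$\rho\in L^{1+1/d}(\Omega\times(0,T)\times\R^d)$ for all $T$.
Thus $\mu_t=\rho(t,x)\,\d x$ for almost every $(\omega,t)$.
The next result is the conditional form of the Krylov--Safonov hitting estimate.

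\begin{thm}\label{thm2}
Assume {\bf A1--A2}. Let $R\ge1$ be an integer with $\E|X_0|^2\le R^2$, and let
$\Sigma:=\Omega\times(0,1)\times[-R,R)^d$. There is $K=K(d,\lambda,\Lambda,R)$ such that
\begin{equation}\label{lower}
\mm\big(\Sigma\cap\{\rho<\delta\}\big)\le\frac K{\log\log(1/\delta)}
\qquad\forall\,\delta\in(0,1/e)\,.
\end{equation}
Consequently, every random set $\Gamma\subset\Sigma$ with $\mm(\Gamma)\ge\eps>0$ satisfies
\begin{equation}\label{hit}
\E\int_0^1 1_\Gamma(t,X_t)\,\d t\ge\frac\eps2\exp\big(-e^{2K/\eps}\big)\,.
\end{equation}
\end{thm}

\begin{remark}\label{rmk:inv}
The time origin can be moved to any $t$, with $\cG_t$ in the role of $\cG_0$.
One can then replace $\P$ by any probability with a bounded or, for admissible $X$,
arbitrary $\cF_t$--measurable density. Taking $\P(\cdot\,|A)$ for all $A\in\cG_t$
gives versions of the two theorems conditional on $\cG_t$. Also, {\bf A1} is
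preserved by stopping, and admissibility is preserved by the rescaling
$r^{-1}(X_{t+r^2\cdot}-x)$ with $r\le1$.
\end{remark}

We turn to the backward equation. Let
\[
\mathcal K:=\big\{(a,\sigma,b):\ a=a^*,\ \ \lambda I+\sigma\sigma^*\le a\le\Lambda I,\ \ |b|\le\Lambda\big\}\,.
\]
This set is compact, and it is convex because $\sigma\mapsto|\sigma^*\xi|^2$ is convex for each $\xi$.
\begin{description}
\item[B1] The coefficients $(a,\sigma,b)$ of \eqref{bspde} form an adapted field
with values in $\mathcal K$, and $f\in L^{d+1}(\Omega\times Q)$ is adapted.
\end{description}
This is the usual super-parabolicity condition. Martingale integrands are
in general only square integrable in time, so we measure derivatives in the sum space
\[
\mathbb X(\OO):=L^{d+1}(\Omega\times Q)+
\Big\{g:\ \E\int_0^T\|g(t)\|_{L^\infty(\OO)}\,\d t<\infty\Big\}
\]
of random fields, with its natural norm. Bounded fields are dense in $\mathbb X(\OO)$.

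\begin{defin}\label{def:sol}
A solution of \eqref{bspde} is a pair of adapted fields $(u,v)$ such that
$u\in L^1(\Omega;C^0(\overline Q))$, $v\in L^2(0,T;L^1(\OO))$ almost surely,
the components of $\nabla u$, $D^2u$, $\nabla v$ belong to $\mathbb X(\OO)$,
and \eqref{bspde} holds when tested with any function in $C_c^\infty(\OO)$.
\end{defin}

For deterministic fields this class contains the usual $W^{1,2}_{d+1}$ solutions
that are continuous on $\overline Q$. The dual statement of Theorem~\ref{thm1}
is a maximum principle of Aleksandrov type.

\begin{thm}\label{thm3}
Assume {\bf B1} and let $(u,v)$ be a solution. For $t\in[0,T)$ set
$\partial_tQ:=([t,T]\times\partial\OO)\cup(\{T\}\times\OO)$. Then, almost surely, for all $x\in\OO$,
\[
u(t,x)\le\E\Big[\sup_{\partial_tQ}u\,\Big|\,\cG_t\Big]
+c_d\Big(\frac{\diam\OO+T\|b\|_\infty}\lambda\Big)^{\frac d{d+1}}
\E\Big[\int_t^T\!\!\int_\OO(f^+)^{d+1}\,\Big|\,\cG_t\Big]^{\frac1{d+1}}.
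\]
\end{thm}

We can now state the H\"older estimate. Any martingale independent of $x$ solves
\eqref{bspde} with $f=0$, so time increments have to be measured after conditioning. Set
\[
Q_r(t,x):=[t,t+r^2]\times\overline{B_r(x)}\,,\qquad
\|f\|_*:=\sup_{t\in[0,T]}\Big\|\E\Big[\int_t^T\!\!\int_\OO|f|^{d+1}\,\Big|\,\cG_t\Big]\Big\|_{L^\infty(\Omega)}^{\frac1{d+1}}.
\]

\begin{thm}\label{thm4}
There are $\alpha\in(0,1)$ and $K>0$, depending only on $d,\lambda,\Lambda$, with
the following property. Assume {\bf B1}, let $(u,v)$ be a solution, and let
$Q_{r_0}(t,x)\subset[0,T]\times\OO$ with $r_0\le1$. Then, for all $r\le r_0$ and
$(s,y)\in Q_r(t,x)$, almost surely,
\[
\big|u(t,x)-\E[u(s,y)\,|\,\cG_t]\big|\le K\Big(\frac r{r_0}\Big)^\alpha
\Big(\|u\|_{L^\infty(\Omega\times Q_{r_0}(t,x))}+r_0^{\frac d{d+1}}\|f\|_*\Big)\,.
\]
In particular, the choice $s=t$ gives a deterministic interior bound on the
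$C^\alpha$ seminorm of $u(t,\cdot)$.
\end{thm}

The first application concerns filtering with correlated noise. It covers any
weak solution of a signal--observation system with bounded Borel coefficients
and nondegenerate private noise.

\begin{cor}\label{cor1}
Let $X$ be admissible with $\E|X_0|^2<\infty$, and let $Y_t:=\int_0^th_s\,\d s+W_t$,
where $h$ is bounded and $(\cF_t)$--progressively measurable. For almost every $t$,
the conditional law of $X_t$ given $(Y_s)_{s\le t}$ is almost surely equivalent
to Lebesgue measure.
\end{cor}

The second concerns the fully nonlinear equation
\begin{equation}\label{isaacs}
-\d u=F(\omega,t,D^2u,\nabla v,\nabla u)\,\d t-v^k\,\d W^k
\qquad\text{in }(0,1)\times B_1\,.
\end{equation}
For $z=(M,N,p)$ write $\ell_{a,\sigma,b}(z):=\frac12a^{ij}M_{ij}+\sigma^{ik}N_{ik}+b^ip_i$.
\begin{description}
\item[B2] $F$ is $(\cG_t)$--progressively measurable, $F(\cdot,0)\in L^1(\Omega\times(0,1))$, and
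$F(\omega,t,z)-F(\omega,t,z')\le\max_{\mathcal K}\ell_{a,\sigma,b}(z-z')$ for all $\omega,t,z,z'$.
\end{description}
No convexity is assumed. The inequality holds for every finite inf--sup of affine functions
with linear parts $\ell_{a,\sigma,b}$, $(a,\sigma,b)\in\mathcal K$, that is, for Isaacs
Hamiltonians in which both noises are controlled.

\begin{cor}\label{cor2}
Assume {\bf B2}, and let $(u,v)$ solve \eqref{isaacs} in the class of
Definition~\ref{def:sol}. There are $\alpha,K>0$, depending only on $d,\lambda,\Lambda$, such that
\[
\sup_{t\in[0,1/2]}\|u(t)\|_{C^{1,\alpha}(\overline{B_{1/2}})}
\le K\|u\|_{L^\infty(\Omega\times(0,1)\times B_1)}\qquad\P\text{-a.s.}
\]
\end{cor}

\begin{remark}
Ellipticity has to come from the private noise: for $X=W$ the conditional law
is a Dirac mass. In Corollary~\ref{cor1} one cannot replace ``almost every $t$''
by ``every $t$'', even without common noise \cite{fabes-kenig}. As in the
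deterministic theory, Theorems~\ref{thm3}--\ref{thm4} are a priori estimates.
We do not claim that the modulus in \eqref{lower} is optimal, and we do not
prove a Harnack inequality.
\end{remark}

\section{The conditional Krylov estimate}\label{sec:upper}

Here we prove Theorem~\ref{thm1}.

\subsection{A transport functional}
Let $\nu$ be the uniform probability on $B_1$. For a probability $\mu$ on $\R^d$
with finite first moment, set
\[
\Phi(\mu):=\sup\Big\{\int x\cdot p\;\pi(\d x,\d p):\ \pi\text{ has marginals $\mu$ and $\nu$}\Big\}\,.
\]
Suppose that $\mu$ has a strictly positive density $\varrho$. By the theorem of
Brenier and McCann \cite{brenier,mccann95}, there is a unique convex function
$\varphi_\mu$ on $\R^d$, with $\varphi_\mu(0)=0$, whose gradient pushes $\mu$ to $\nu$.
It is $1$--Lipschitz. By \cite[\S\,4]{mccann97}, the absolutely continuous part of
the nonnegative matrix measure $D^2\varphi_\mu$ satisfies
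$\det D^2_{ac}\varphi_\mu=|B_1|\varrho$ almost everywhere. The arithmetic--geometric
mean inequality then gives, almost everywhere,
\begin{equation}\label{amgm}
\tr(A\,D^2_{ac}\varphi_\mu)\ge d\,\big(|B_1|\,\varrho\det A\big)^{1/d}
\qquad\text{for all symmetric }A\ge0\,.
\end{equation}
Moreover, $x\cdot p\le\varphi_\mu(x)+\varphi_\mu^*(p)$, with equality for
$p=\nabla\varphi_\mu(x)$. Hence, for any $\mu'$ with finite first moment,
\begin{equation}\label{young}
\Phi(\mu)=\int x\cdot\nabla\varphi_\mu\,\d\mu\,,\qquad
\Phi(\mu')-\Phi(\mu)\le\int\varphi_\mu\,\d(\mu'-\mu)\,.
\end{equation}
The map $\varrho\mapsto\varphi_\mu$ is continuous from $L^1$ to the topology of locally
uniform convergence. This follows from the Ascoli theorem, the almost everywhere
convergence of gradients of convex functions, and uniqueness. The potentials
used below are therefore measurable in $\omega$.

\subsection{Approximation}
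We may assume that $X_0$ is bounded. Indeed, $X-X_01_{\{|X_0|>n\}}$ has the same
increments as $X$ and coincides with it on $\{|X_0|\le n\}$.

Suppose for now that the coefficients are bounded and simple. Thus there is a
partition $0=t_0<\dots<t_N=T$ such that they equal $\cF_{t_i}$--measurable variables
$b_i,\sigma_i,\bar\sigma_i$ on $(t_i,t_{i+1}]$. Let $h_i:=t_{i+1}-t_i$ and
$h:=\max_ih_i$; by refining the partition, $h$ can be made arbitrarily small.
Writing $X_i:=X_{t_i}$, we split each step as
\[
Y_i:=X_i+\bar\sigma_i(\bar W_{t_{i+1}}-\bar W_{t_i})\,,\qquad
X_{i+1}=Y_i+b_ih_i+\sigma_i(W_{t_{i+1}}-W_{t_i})\,.
\]
Let $\gamma_r$ be the centred Gaussian density with covariance $r^2I$. Fix $\eps>0$,
and let $Z$ have density $\gamma_\eps$ and be independent of everything else.
For an integrable random vector $\xi$ put
\[
\Psi(\xi):=\E\,\Phi\big(\operatorname{Law}(\xi+Z\,|\,\cG)\big)\,.
\]
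Let $\varrho_i>0$ be the conditional density of $Y_i+Z$ given $\cG$, and let
$\varphi_i$ be the corresponding potential. By \eqref{immersion}, both are
$\cG_{t_i}$--measurable.

\subsection{Uniform estimates}
We begin with the common noise. The vector $\Pi_i:=\nabla\varphi_i(Y_i+Z)$ has
conditional law $\nu$ given $\cG$. So the conditional law of $(X_{i+1}+Z,\Pi_i)$
is a competitor in the definition of $\Phi$. Since $(\Pi_i,\sigma_i)$ is
independent of $W_{t_{i+1}}-W_{t_i}$ and $|\Pi_i|\le1$, the identity in \eqref{young} yields
\begin{equation}\label{common}
\Psi(X_{i+1})\ge\E[(X_{i+1}+Z)\cdot\Pi_i]
=\Psi(Y_i)+h_i\E[b_i\cdot\Pi_i]\ge\Psi(Y_i)-h_i\E|b_i|\,.
\end{equation}

For the private noise, let $\varphi_i^\eps:=\varphi_i*\gamma_\eps$, so that
$|D^3\varphi_i^\eps|\le c\eps^{-2}$. The inequality in \eqref{young} gives
\[
\Psi(Y_i)-\Psi(X_i)\ge\E\big[\varphi_i^\eps(Y_i)-\varphi_i^\eps(X_i)\big]\,.
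\]
We expand $\varphi^\eps_i$ to second order at $X_i$, use that the increment of
$\bar W$ is independent of $\cF_{t_i}$, and then replace $X_i$ by $Y_i$ in the Hessian.
The right-hand side becomes
\[
\frac{h_i}2\,\E\tr\big(\bar a_iD^2\varphi_i^\eps(Y_i)\big)+O(\eps^{-2}h_i^{3/2})\,,
\]
where the implicit constant depends only on $d$ and $\|\bar\sigma\|_\infty$.
As $D^2\varphi_i^\eps\ge(D^2_{ac}\varphi_i)*\gamma_\eps$, it follows from \eqref{amgm} that
\begin{equation}\label{private}
\Psi(Y_i)-\Psi(X_i)\ge\frac{d|B_1|^{1/d}}2\,h_i\,
\E\big[(\varrho_i(Y_i+Z)\det\bar a_i)^{1/d}\big]-O(\eps^{-2}h_i^{3/2})\,.
\end{equation}
Potentials are $1$--Lipschitz, so \eqref{young} also gives
$\Psi(X_N)-\Psi(X_0)\le\E|X_T-X_0|$. Summing \eqref{common} and \eqref{private}
over $i$, we obtain
\begin{equation}\label{sum}
S:=\sum_ih_i\,\E\big[(\varrho_i(Y_i+Z)\det\bar a_i)^{1/d}\big]
\le\frac2{d|B_1|^{1/d}}\Big(\E|X_T-X_0|+\E\int_0^T|b_t|\,\d t\Big)+O(\eps^{-2}T\sqrt h)\,.
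\end{equation}

Now let $f\ge0$ be a random field. Conditioning on $\cG$ shows that
\[
\E\,\frac{f^{d+1}(t,Y_i+Z)}{\varrho_i(Y_i+Z)}=\E\int_{\R^d}f^{d+1}(t,x)\,\d x\,.
\]
Writing $(\det\bar a_i)^{\frac1{d+1}}f=(\varrho_i\det\bar a_i)^{\frac1{d+1}}\cdot f\varrho_i^{-\frac1{d+1}}$
and using the H\"older inequality, we get
\begin{equation}\label{discrete}
\sum_i\E\int_{t_i}^{t_{i+1}}(\det\bar a_i)^{\frac1{d+1}}f(t,Y_i+Z)\,\d t
\le S^{\frac d{d+1}}\Big(\E\int_0^T\!\!\int_{\R^d}f^{d+1}\Big)^{\frac1{d+1}}.
\end{equation}

\subsection{Passage to the limit}
Assume first that $f$ is continuous in $x$. Letting $h\to0$ and then $\eps\to0$
in \eqref{sum}--\eqref{discrete}, the Fatou lemma gives \eqref{krylov} for bounded simple
coefficients. General coefficients are limits of such ones in
$L^1\times L^2\times L^2$ on $\Omega\times(0,T)$. The corresponding processes
converge in $L^1(\Omega;C^0([0,T];\R^d))$, and the Fatou lemma applies again along a subsequence.

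Finally, the left-hand side of \eqref{krylov} is the integral of $f$ against a
measure $\mathfrak n$, which is finite because $(\det\bar a)^{1/(d+1)}\le1+|\bar\sigma|^2$.
Finite sums of products $1_A(\omega,t)\phi(x)$, with $\phi\in C^0_c(\R^d)$, are
dense in $L^{d+1}(\mm+\mathfrak n)$, and \eqref{krylov} holds for their absolute values.
It therefore holds for bounded $f$ with bounded support, and for all $f\ge0$
by monotone convergence. Theorem~\ref{thm1} is proved.

\section{Lower bound on the conditional density}\label{sec:lower}

This section contains the proof of Theorem~\ref{thm2}. Throughout, $X$ is
admissible, $k\ge1$, and $\theta:=(32d\Lambda)^{-1}$.

\subsection{Critical cubes}
Let $D$ be a cube with centre $z$ and side $r\le1$. We say that $D$ is
\emph{critical at time $t$} if
\begin{equation}\label{critical}
\mu_t\big(B_{c_0\sqrt k\,r}(z)\big)\ge e^{-k}r^d
\qquad\text{and}\qquad
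\int e^{-4|y-z|^2/r^2}\mu_t(\d y)\le c_0e^{-k}r^d\,.
\end{equation}
This event belongs to $\cG_t$. The constant $c_0=c_0(d)$ is fixed by the next lemma.

\begin{lem}\label{lem:crit}
If $c_0$ is large enough, then $D$ is critical at time $t$ as soon as some $x\in D$ satisfies
\[
\gamma_{r/2}*\mu_t(x)<e^{-k}\le\gamma_r*\mu_t(x)\,,\qquad\gamma_{2r}*\mu_t(x)\le e^k\,.
\]
\end{lem}

\begin{proof}
We have $\gamma_r(y)=2^de^{-3|y|^2/(8r^2)}\gamma_{2r}(y)$. Let $l^2:=8(d+3)k/3$.
The contribution of $\{|y-x|\ge lr\}$ to $\gamma_r*\mu_t(x)$ is at most
$2^de^{-(d+3)k}e^k\le\frac12e^{-k}$. Hence
$\mu_t(B_{lr}(x))\ge\frac12(2\pi)^{d/2}r^de^{-k}\ge r^de^{-k}$, which gives the
first condition. The second follows from
$\gamma_{r/2}(x-y)\ge(\pi r^2/2)^{-d/2}e^{-d}e^{-4|y-z|^2/r^2}$.
\end{proof}

Shortly after a cube has been critical, the density takes intermediate values on a fixed fraction of it.

\begin{lem}\label{lem:inter}
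There are $L\ge2$ and $c_1>0$, depending only on $d,\lambda,\Lambda$, with the
following property. Let $A\in\cG_t$ be an event on which $D$ is critical at
time $t$, and let $J:=[t+\theta r^2/2,\,t+\theta r^2)$. Then
\[
\mm\big((A\times J\times D)\cap\{e^{-Lk}\le\rho\le Le^{-k}\}\big)\ge c_1\P(A)\,r^{d+2}\,.
\]
\end{lem}

\begin{proof}
We may assume $\P(A)>0$.

\emph{Step 1: little mass enters $D$.} Let $s\in J$ and $\zeta:=|X_t-z|$. The drift
moves $X$ by at most $r$ during $[t,s]$. So, if $\zeta\ge(\sqrt d+2)r$ and $X_s\in D$,
the martingale part of $X_s-X_t$ has a component of size at least $\zeta/2$ in the
$\cF_t$--measurable direction of $z-X_t$. This component has quadratic variation
at most $\Lambda\theta r^2\le r^2/32$. The exponential martingale inequality gives
\[
\P(X_s\in D\,|\,\cF_t)\le c\,e^{-4|X_t-z|^2/r^2}\,,
\]
where $c$ accounts for the case $\zeta<(\sqrt d+2)r$. By the second condition in \eqref{critical},
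\begin{equation}\label{step1}
\int_{A\times J\times D}\rho\,\d\mm=\E\Big[1_A\int_J1_D(X_s)\,\d s\Big]
\le c\,e^{-k}\P(A)\,r^{d+2}\,.
\end{equation}

\emph{Step 2: a change of measure.} Let $B':=B_{c_0\sqrt k\,r}(z)$ and $t':=t+\theta r^2/2$. Define
\[
\eta_s:=1_{B'}(X_t)\,\bar\sigma_s^{-1}\frac{z-X_t}{t'-t}\,,\qquad
\mathcal E:=\exp\Big(\int_t^{t'}\eta_s\cdot\d\bar W_s-\frac12\int_t^{t'}|\eta_s|^2\,\d s\Big)\,,
\]
and the two probabilities
\[
\d\Q_0:=\frac{1_A\,1_{B'}(X_t)}{\P(A)\,\mu_t(B')}\,\d\P\,,\qquad
\d\Q:=\mathcal E\,\d\Q_0\,.
\]
By {\bf A2} we have $\int_t^{t'}|\eta_s|^2\,\d s\le c_2k$ with $c_2=c_2(d,\lambda,\Lambda)$.
Together with the first condition in \eqref{critical}, this gives
\begin{equation}\label{dens}
\E_{\Q_0}\mathcal E^2\le e^{c_2k}\,,\qquad
\frac{\d\Q_0}{\d\P}\le\frac{e^k\,1_A}{r^d\,\P(A)}\,.
\end{equation}
By the Girsanov theorem, after time $t$ the pair formed by $W$ and
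$\widetilde W:=\bar W-\int_t^{\cdot\wedge t'}\eta_s\,\d s$ is an
$(\cF_s)$--Wiener process under $\Q$. In particular the increments of $W$ after
time $t$ keep their law and remain independent of $\cG_t$. Since $\Q=\P(\cdot\,|A)$
on $\cG_t$, we conclude that
\begin{equation}\label{same}
\Q=\P(\cdot\,|A)\qquad\text{on }\cG\,.
\end{equation}
The added drift displaces $X$ by exactly $z-X_t$. Hence, $\Q$--almost surely,
\[
X_s-z=\int_t^sb\,\d\tau+\int_t^s\sigma\,\d W+\int_t^s\bar\sigma\,\d\widetilde W
\qquad\forall\,s\in J\,.
\]
Thus $\E_\Q|X_s-z|^2\le2(\Lambda\theta r^2)^2+2d\Lambda\theta r^2\le r^2/8$, and so
\begin{equation}\label{half}
\Q(X_s\in D)\ge\tfrac12\qquad\forall\,s\in J\,.
\end{equation}

\emph{Step 3: enough mass spreads over $D$.} Split $\Omega\times J\times D$ into
the set $\Gamma_0$ where $\rho<e^{-Lk}$ and its complement $\Gamma_1$. By \eqref{dens},
\[
\E_{\Q_0}\int_J1_{\Gamma_0}(s,X_s)\,\d s
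\le\frac{e^k}{r^d\,\P(A)}\int_{\Gamma_0}1_A\,\rho\,\d\mm\le e^{k-Lk}|J|\,.
\]
For $L\ge c_2+4$, the Cauchy--Schwarz inequality then gives
\[
\E_\Q\int_J1_{\Gamma_0}(s,X_s)\,\d s\le e^{(c_2+1-L)k/2}|J|\le\tfrac14|J|\,.
\]
In view of \eqref{half}, the expected time spent in $\Gamma_1$ under $\Q$ is at least $|J|/4$.
The density of $\Q$ is $\cF_{t'}$--measurable, so Theorem~\ref{thm1} applies under $\Q$
on $J$, by Remark~\ref{rmk:inv}. It yields
\[
\frac{\theta r^2}8\le\E_\Q\int_J1_{\Gamma_1}(s,X_s)\,\d s
\le c\,r^{\frac d{d+1}}\big(\E_\Q|\Gamma_1|\big)^{\frac1{d+1}}\,,
\]
where $|\Gamma_1|$ is the Lebesgue measure of the $\omega$--section. This variable is
$\cG$--measurable, so \eqref{same} gives
\[
\mm\big((A\times J\times D)\cap\{\rho\ge e^{-Lk}\}\big)\ge2c_1\P(A)\,r^{d+2}\,,
\]
with $c_1>0$ independent of $L$. By \eqref{step1}, the part of $A\times J\times D$
where $\rho>Le^{-k}$ has measure at most $cL^{-1}\P(A)r^{d+2}$.
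It remains to take $L\ge c/c_1$.
\end{proof}

\subsection{An adapted covering}
From here to the end of the section, $c$ may also depend on $R$. Set
\[
I_k:=\mm\big((\Omega\times(0,2)\times[-R,R)^d)\cap\{e^{-Lk}\le\rho\le Le^{-k}\}\big)\,.
\]
For an integer $N\ge1$, let $S^N$ be the set of $(\omega,t,x)\in\Sigma$ such that
\[
\gamma_{2^{-N}}*\mu_t(x)<e^{-k}\le\gamma_1*\mu_t(x)\,,\qquad
\sup_{r>0}\gamma_r*\mu_t(x)\le e^k\,.
\]
We claim that
\begin{equation}\label{cover}
\mm(S^N)\le c\,I_k\,.
\end{equation}

Let $\mathcal D$ be the finite family of half-open dyadic cubes in $[-R,R)^d$
with side $r_D\in[2^{-N},1]$. If $(\omega,t,x)\in S^N$, then $\gamma_r*\mu_t(x)$
crosses the level $e^{-k}$ between two consecutive dyadic values of $r$.
By Lemma~\ref{lem:crit}, $x$ lies in a cube of $\mathcal D$ that is critical at time $t$.

Let $h:=\theta4^{-N}$, fix $\tau\in(0,h)$, and consider the times $t_i:=\tau+ih<1$,
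$i\ge0$. We select pairs $(t_i,D)$ in chronological order. Once $(t_i,D)$ is
selected, $D$ is called \emph{active} during $[t_i,t_i+\theta r_D^2)$. At each $t_i$
we run through $\mathcal D$ from the largest cubes to the smallest, and we select $(t_i,D)$
if $D$ is critical at time $t_i$ and is not contained in a cube that is already active.
The event $A_{i,D}$ that $(t_i,D)$ is selected belongs to $\cG_{t_i}$.

At time $t_i$, the section $S^N_{t_i}$ is covered by active cubes. Each selection
stays active for at most $\theta r_D^2/h$ grid times. Therefore
\begin{equation}\label{count}
\sum_ih\,\E|S^N_{t_i}|\le\theta\sum_{i,D}\P(A_{i,D})\,r_D^{d+2}\,.
\end{equation}

Next, for each $\omega$, the half cylinders
$[t_i+\theta r_D^2/2,\,t_i+\theta r_D^2)\times D$ of the selected pairs are disjoint.
Indeed, let $(t_i,D)$ be selected before $(t_j,D')$, with $D\cap D'\ne\emptyset$.
If $D'\subset D$, then the first selection has expired at time $t_j$, that is,
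$t_j\ge t_i+\theta r_D^2$. Otherwise $r_{D'}\ge2r_D$, and
$t_j+\theta r_{D'}^2/2\ge t_i+2\theta r_D^2$. In both cases the time intervals are disjoint.

We apply Lemma~\ref{lem:inter} to each $A_{i,D}$ and sum. By disjointness, the
right-hand side of \eqref{count} is at most $\theta c_1^{-1}I_k$. The average of the
left-hand side over $\tau\in(0,h)$ equals $\mm(S^N)$, and \eqref{cover} follows.

\subsection{Conclusion}
The weak $(1,1)$ maximal inequality, applied to the probability $\mu_t$, gives
\[
\mm\big(\Sigma\cap\{\textstyle\sup_r\gamma_r*\mu_t>e^k\}\big)\le c\,e^{-k}\,.
\]
By the Jensen inequality,
$-\log\gamma_1*\mu_t(x)\le\frac d2\log2\pi+\frac12\int|x-y|^2\mu_t(\d y)$.
The right-hand side has integral at most $c$ over $\Sigma$, so
$\mm(\Sigma\cap\{\gamma_1*\mu_t<e^{-k}\})\le c/k$. Finally,
$\gamma_{2^{-N}}*\mu_t\to\rho(t,\cdot)$ $\mm$--almost everywhere.
Letting $N\to\infty$ in \eqref{cover} and using the Fatou lemma, we obtain
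\begin{equation}\label{levels}
V(k):=\mm\big(\Sigma\cap\{\rho<e^{-k}\}\big)\le c\,I_k+\frac ck\qquad\forall\,k\ge1\,.
\end{equation}

Take $k_j:=(2L)^j$, $j\ge0$. The intervals $[e^{-Lk_j},Le^{-k_j}]$ are disjoint,
because $L<e^{Lk_j}$. Hence $\sum_jI_{k_j}\le2(2R)^d$. Since $V$ is nonincreasing,
\eqref{levels} gives
\[
(n+1)V(k_n)\le\sum_{j=0}^nV(k_j)\le c\qquad\forall\,n\ge0\,.
\]
Choosing the largest $n$ with $k_n\le\log(1/\delta)$ proves \eqref{lower}.
For $\delta:=\exp(-e^{2K/\eps})$, the set $\Gamma\cap\{\rho\ge\delta\}$ then has
measure at least $\eps/2$, which proves \eqref{hit} and Theorem~\ref{thm2}.

\section{The backward equation}\label{sec:back}

We now prove Theorems~\ref{thm3} and \ref{thm4}. Assume {\bf B1}, and let $(u,v)$ be a solution.

We first record the forward estimates in conditional form, using Remark~\ref{rmk:inv}.
Let $X$ be admissible and start at time $t$ from a point of an open set $U\subset\OO$.
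Let $\tau$ be its exit time from $U$, and $s\in[t,T]$. Theorem~\ref{thm1}, applied to the
stopped process, gives for every random field $g$
\begin{equation}\label{condK}
\E\Big[\int_t^{s\wedge\tau}|g(q,X_q)|\,\d q\,\Big|\,\cG_t\Big]
\le c_d\Big(\frac{\diam U+(s-t)\|b\|_\infty}\lambda\Big)^{\frac d{d+1}}
\E\Big[\int_t^s\!\!\int_U|g|^{d+1}\,\Big|\,\cG_t\Big]^{\frac1{d+1}}.
\end{equation}
Theorem~\ref{thm2} with $R=1$ and a rescaling give $p=p(d,\lambda,\Lambda)\in(0,1)$
such that, if $l\le1$, $|X_t-x|\le l$, and $\Gamma\subset\Omega\times Q_l(t,x)$ is a random set, then
\begin{equation}\label{condKS}
\E\Big[\int_t^{t+l^2}1_\Gamma(q,X_q)\,\d q\,\Big|\,\cG_t\Big]\ge p\,l^2
\qquad\text{on the event }\Big\{\E\big[|\Gamma|\,\big|\,\cG_t\big]\ge\tfrac12|Q_l(t,x)|\Big\}\,.
\end{equation}
Lastly, the Doob inequality gives, for $l\le1$,
\begin{equation}\label{exit}
\E\Big[\sup_{t\le q\le t+l^2}|X_q-X_t|\,\Big|\,\cG_t\Big]\le c\,l\,.
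\end{equation}

\subsection{The duality relation}
The forward equation with measurable coefficients need not be well posed.
An approximate duality is enough for our purposes.

\begin{lem}\label{lem:dual}
Let $U$ be open with $\overline U\subset\OO$, and let $(t,x)\in[0,T)\times U$.
There are admissible processes $X^n$ with $X^n_t=x$ and drift bounded by
$\|b\|_\infty$ such that, with $\tau_n$ their exit times from $U$,
\begin{equation}\label{dual}
u(t,x)=\lim_{n\to\infty}\E\Big[u(s\wedge\tau_n,X^n_{s\wedge\tau_n})
+\int_t^{s\wedge\tau_n}f(q,X^n_q)\,\d q\,\Big|\,\cG_t\Big]
\end{equation}
in $L^1(\Omega)$, uniformly in $s\in[t,T]$.
\end{lem}

\begin{proof}
Extend $(a,\sigma,b)$ by $(I,0,0)$ outside $Q$. Let a subscript $n$ denote convolution
in $x$ with a standard mollifier of radius $1/n$. By convexity,
$(a_n,\sigma_n,b_n)$ takes values in $\mathcal K$. So
$\bar\sigma^n:=(a_n-\sigma_n\sigma_n^*)^{1/2}$ is Lipschitz in $x$, uniformly in $(\omega,t)$,
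and the strong solution of
\[
\d X^n=b_n(q,X^n)\,\d q+\sigma_n(q,X^n)\,\d W+\bar\sigma^n(q,X^n)\,\d\bar W\,,\qquad X^n_t=x\,,
\]
is admissible. Put $z:=(D^2u,\nabla v,\nabla u)$ and
\[
g^n:=\big(\ell_{a,\sigma,b}(z)+f\big)_n-\ell_{a_n,\sigma_n,b_n}(z_n)\,.
\]
For large $n$, the field $u_n$ is smooth in $x$ near $\overline U$ and satisfies the
mollified equation there. By the It\^o--Wentzell formula \cite[\S\,3.3]{kunita},
\[
s\mapsto u_n(s\wedge\tau_n,X^n_{s\wedge\tau_n})+\int_t^{s\wedge\tau_n}g^n(q,X^n_q)\,\d q
\]
is a local martingale. By \eqref{condK}, for every random field $g$,
\begin{equation}\label{X}
\E\int_t^{T\wedge\tau_n}|g(q,X_q^n)|\,\d q\le C\|g\|_{\mathbb X(U)}\,,
\end{equation}
with $C$ independent of $n$. The local martingale is thus dominated by an
integrable variable, and is a martingale. This gives \eqref{dual}, without the limit,
for $(u_n,g^n)$ in place of $(u,f)$.

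The linear maps $(z,f)\mapsto g^n-f$ are bounded from $\mathbb X(\OO)$ to $\mathbb X(U)$,
uniformly in $n$. For bounded $(z,f)$, the image tends to $0$ in $L^{d+1}$ by dominated
convergence. By density, $g^n\to f$ in $\mathbb X(U)$. Also
$\E\sup_{[0,T]\times\overline U}|u_n-u|\to0$. The conclusion follows from \eqref{X}.
\end{proof}

By optional stopping, \eqref{dual} also holds for $u-M$, where $M$ is any bounded
continuous $(\cG_t)$--martingale independent of $x$.

\subsection{Maximum principle}
In \eqref{dual} take $s=T$. The first term is bounded by the supremum of $u$ over
$([t,T]\times\partial U)\cup(\{T\}\times U)$, and the second by \eqref{condK} with $g=f^+$.
Now choose $U=\{x\in\OO:\operatorname{dist}(x,\partial\OO)>\eps\}$ and let $\eps\to0$.
Since $u\in L^1(\Omega;C^0(\overline Q))$, Theorem~\ref{thm3} follows.

\subsection{H\"older continuity}
Fix $(t,x)$ and $r_0$ as in Theorem~\ref{thm4}; we may assume that the right-hand
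side of the estimate is finite. For $r\le r_0$ define
\[
\osc(r):=\inf_M\|u-M\|_{L^\infty(\Omega\times Q_r(t,x))}\,,
\]
where $M$ ranges over the bounded continuous $(\cG_s)$--martingales on $[t,t+r^2]$.
We show that, for some $\kappa=\kappa(d,\lambda,\Lambda)\in(0,1/2]$,
\begin{equation}\label{decay}
\osc(\kappa^2r)\le\Big(1-\frac p8\Big)\osc(r)+c\,H\,,\qquad H:=r^{\frac d{d+1}}\|f\|_*\,.
\end{equation}
Let $N>\osc(r)$, and choose $M$ such that $w:=u-M$ satisfies $|w|\le N$ on $Q_r(t,x)$.
Set $l:=\kappa r$ and $t_1:=t+(\kappa l)^2$, so that $Q_l(t_1,x)\subset Q_r(t,x)$.
In both steps below, \eqref{condK} bounds the contribution of $f$ to \eqref{dual} by $cH$.

\emph{Step 1: improvement at time $t_1$.} Split $\Omega\times Q_l(t_1,x)$ into
$\Gamma^+:=\{w\ge0\}$ and $\Gamma^-:=\{w<0\}$, and let
\[
A:=\Big\{\E\big[|\Gamma^+|\,\big|\,\cG_{t_1}\big]\ge\tfrac12|Q_l(t_1,x)|\Big\}\in\cG_{t_1}\,.
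\]
Let $|y-x|\le l$. We apply \eqref{dual} to $w+N$ at the point $(t_1,y)$, with $U=B_r(x)$,
and average over $s\in[t_1,t_1+l^2]$. The function $w+N$ is nonnegative, and is at least
$N$ on $\Gamma^+$. By \eqref{exit}, the conditional probability that $X^n$ leaves $U$ before
time $t_1+l^2$ is at most $c\kappa$. Hence \eqref{condKS} gives
\[
w(t_1,y)+N\ge(p-c\kappa)N-cH\qquad\text{on }A\,.
\]
On $\Omega\setminus A$, the same argument with $\Gamma^-$ gives this bound for $N-w(t_1,y)$.
Take $\kappa$ with $c\kappa\le p/2$, and set $\xi:=\frac{pN}4(1_A-1_{\Omega\setminus A})$.
By continuity in $y$, almost surely,
\begin{equation}\label{slice}
|w(t_1,y)-\xi|\le\Big(1-\frac p4\Big)N+cH\qquad\forall\,y\in\overline{B_l(x)}\,.
\end{equation}

\emph{Step 2: propagation to earlier times.} Let $(t',y)\in Q_{\kappa l}(t,x)$, so that $t'\le t_1$.
We apply \eqref{dual} to $w$ at $(t',y)$, with $U=B_l(x)$ and $s=t_1$, and subtract
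$\E[\xi\,|\,\cG_{t'}]$. On $\{\tau_n\ge t_1\}$ we use \eqref{slice}. The complementary event
has conditional probability at most $c\kappa$ by \eqref{exit}, and there we use $|w-\xi|\le2N$.
Decreasing $\kappa$ if necessary, we get
\[
\big|w(t',y)-\E[\xi\,|\,\cG_{t'}]\big|\le\Big(1-\frac p4+c\kappa\Big)N+cH
\le\Big(1-\frac p8\Big)N+cH\,.
\]
Since $M_{t'}+\E[\xi\,|\,\cG_{t'}]$ is a bounded continuous martingale, \eqref{decay} follows.

Choose $\alpha\in(0,\frac d{d+1})$ with $\kappa^{2\alpha}>1-p/8$. Iterating \eqref{decay}
along the radii $\kappa^{2j}r_0$, and using that $\osc$ is nondecreasing, we find
\[
\osc(r)\le c\Big(\frac r{r_0}\Big)^\alpha
\Big(\|u\|_{L^\infty(\Omega\times Q_{r_0}(t,x))}+r_0^{\frac d{d+1}}\|f\|_*\Big)
\qquad\forall\,r\le r_0\,.
\]
The quantity $u(t,x)-\E[u(s,y)\,|\,\cG_t]$ is unchanged when a martingale is
subtracted from $u$. For $(s,y)\in Q_r(t,x)$ its modulus is therefore at most $2\osc(r)$.
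Theorem~\ref{thm4} is proved.

\section{Applications}\label{sec:app}

\subsection{The filtering density}
We prove Corollary~\ref{cor1}. Theorem~\ref{thm2}, applied on each interval
$(j,j+1)$ and for all large $R$, shows that $\rho>0$ $\mm$--almost everywhere
for any admissible process with square integrable initial value.

Fix $T>0$ and set $h=0$ after time $T$. By the Girsanov theorem there is a probability
$\widetilde\P$, equivalent to $\P$, under which $(Y,\bar W)$ is an $(\cF_t)$--Wiener process. Then
\[
\d X=(b-\sigma h)\,\d t+\sigma\,\d Y+\bar\sigma\,\d\bar W
\]
is admissible under $\widetilde\P$, with common noise $Y$ and a larger $\Lambda$.
Let $\mathscr Y_t:=\sigma(Y_s:s\le t)$. For almost every $t<T$, the $\widetilde\P$--law
of $(\omega,X_t)$ on $\mathscr Y_t\otimes\mathscr B(\R^d)$ is thus equivalent to
$\widetilde\P\otimes\d x$. Since $\P$ and $\widetilde\P$ are equivalent, its $\P$--law is
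equivalent to $\P\otimes\d x$. Disintegration gives the claim.

\subsection{Fully nonlinear equations}
We prove Corollary~\ref{cor2} by the method of incremental quotients \cite[\S\,5.3]{caf-cab}.
For small $e\in\R^d$ let $\delta_eu:=u(\cdot+e)-u$, and let $z:=(D^2u,\nabla v,\nabla u)$.
By {\bf B2}, the increment $\delta_e[F(z)]$ lies between the minimum and the maximum
of $\ell_{a,\sigma,b}(\delta_ez)$ over $\mathcal K$. As $\mathcal K$ is compact and convex,
measurable selection provides an adapted $\mathcal K$--valued field with
$\delta_e[F(z)]=\ell_{a,\sigma,b}(\delta_ez)$. So $(\delta_eu,\delta_ev)$ solves an equation
of the form \eqref{bspde} with $f=0$ on a slightly smaller ball.

Let $N:=\|u\|_{L^\infty}$, and decrease $\alpha$ so that $1/\alpha$ is not an integer.
Suppose that $|\delta_eu|\le cN|e|^\beta$ on a cylinder $[0,T']\times B_{R'}$ for all small $e$;
this is true for $\beta=0$. Theorem~\ref{thm4} then gives, on a smaller cylinder,
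\begin{equation}\label{boot}
[\delta_eu(t)]_{C^\alpha}\le cN|e|^\beta\,,\qquad\text{hence}\qquad
|\delta_e\delta_eu|\le cN|e|^{\beta+\alpha}\,.
\end{equation}
From $\delta_{2e}u=2\delta_eu+\delta_e\delta_eu$ we have
\[
|\delta_eu|\le2^{-n}|\delta_{2^ne}u|+\sum_{j=0}^{n-1}2^{-j-1}|\delta_{2^je}\delta_{2^je}u|\,.
\]
Take $n$ such that $2^n|e|$ is comparable to a small fixed length. If $\beta+\alpha\ne1$,
this gives $|\delta_eu|\le cN|e|^{\min\{\beta+\alpha,1\}}$. After $\lceil1/\alpha\rceil$ steps
we reach $\beta=1$. The first bound in \eqref{boot} then shows that the difference
quotients of $u(t)$ are bounded by $cN$ in $C^\alpha(\overline{B_{1/2}})$ for all $t\le1/2$.
By continuity of $u$, the exceptional null set can be chosen independently of $t$ and $e$.
This proves Corollary~\ref{cor2}.

\end{document}
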